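\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\bq}{\mathbf q}
\newcommand{\bA}{\mathbb A}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Global bubbles and spikes]{Global bubble and spike solutions of the Rayleigh-Taylor problem in 2d}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global in time analytic solutions of the 2d free boundary Euler equations for a fluid lying above a vacuum. They are periodic, have large amplitude, and violate the Taylor sign condition at every time. In each period the interface forms a bubble rising at constant speed and a spike in free fall. The curvature at the tip of the spike grows like $t^3$ and its acceleration exceeds gravity by a multiple of $t^{-5}$, as predicted by Clavin and Williams. The regime persists under small analytic perturbations, after adjusting finitely many modes.
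\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The background and the main result}
Let the $x$-axis point downward, and let an ideal fluid of unit density occupy a plane region $\Omega(t)$ \emph{above} an interface $\Sigma(t)$, with vacuum below. With unit gravity and no surface tension, the irrotational motion is governed by
\begin{equation}\label{euler}
\begin{cases}
\mathbf v_t+\mathbf v\cdot\nabla \mathbf v=-\nabla P+(1,0),\quad \operatorname{div}\mathbf v=\operatorname{curl}\mathbf v=0 &\text{in }\Omega(t),\\
P=0&\text{on }\Sigma(t),\\
\Sigma(t)\text{ moves with the fluid},\qquad \mathbf v\to0\ \text{ as }x\to-\infty .
\end{cases}
\end{equation}
We consider flows that are $2\pi$-periodic in $y$ and symmetric about $y=0$. This is the classical \emph{Rayleigh-Taylor problem} \cite{Taylor} at Atwood number one.

The local theory of free surface flows in Sobolev spaces requires the \emph{Taylor sign condition} $-\partial P/\partial\vec n>0$; see Wu \cite{Wu}. When it fails, a mode of frequency $k$ grows like $e^{c\sqrt k\,t}$ and the problem is ill-posed \cite{Ebin}. Short time solutions still exist for analytic data \cite{SS,ABZ}. Su \cite{Su} reached the Gevrey-2 class, and showed that a pair of point vortices can drive a water wave from the stable into the unstable regime. These results do not describe what the instability eventually produces.

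The global results known to us avoid this question. Those for small water waves \cite{IP,AD}, and the recent one with retreating point vortices \cite{SSW}, concern the stable regime. The solutions of Duchon-Robert type \cite{DR,BSW} stay near a flat interface. The explicit flows with conic boundaries, reviewed in \cite{LP}, are not periodic and do not feel gravity.

There is, however, a classical physical picture of the late stage. The vacuum rises into the fluid as a row of \emph{bubbles} of constant speed \cite{DT,Layzer,BC,Gar,VB}. Between them the fluid falls freely in thin \emph{spikes}. Clavin and Williams \cite{CW} predicted that the curvature at the tip of a spike grows like $t^3$, and that its acceleration overshoots gravity by an amount of order $t^{-5}$. The picture is supported by computations \cite{BMO,DJC}, by matched asymptotics \cite{CS}, and by the study of complex singularities \cite{Tanveer}. To our knowledge it has not been proved for any solution, which leads to the following question.

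\medskip
\noindent\textbf{\emph{Question 1:}} Does \eqref{euler} have solutions that stay smooth for all time and consist of steadily rising bubbles and freely falling spikes?
\medskip

We show that it does.

\begin{theorem}\label{main}
There are constants $U,\mu>0$ and an infinite dimensional family of analytic initial data for which \eqref{euler} has a solution on $0\le t<\infty$. At every time the interface is an embedded analytic curve, of finite length per period. Each of these solutions has the following properties.
\begin{itemize}
\item[(1)] \emph{(Bubble.)} In the frame rising with speed $U$, the interface converges on bounded sets to the surface of a steady bubble. The convergence holds with all derivatives, at the rate $e^{-\mu t}$.
\item[(2)] \emph{(Spike.)} There are constants $c>0$, $c_0$, $c_1$ such that the position $x_s$ and the curvature $\kappa_s$ of the tip satisfy $x_s=\frac12t^2+c_1t+c_0+O(t^{-3})$ and
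\[
\kappa_s=c\,t^3\big(1+O(t^{-1/4})\big),\qquad
\ddot x_s=1+\frac{2}{c\,t^5}\big(1+O(t^{-1/4})\big).
\]
\item[(3)] \emph{(Taylor sign.)} For all $t\ge0$, $-\partial P/\partial\vec n$ is negative near the top of the bubble and positive along the spike. Every surface particle near the top, except the top itself, passes from the first region into the second.
\end{itemize}
\end{theorem}

The laws in (2), including the coefficient $2/c$, are the formulas (1) and (2) of \cite{DJC}.

\begin{remark}
Theorem \ref{quant} gives the precise statement. We cut off the infinite jet of a steady bubble and add an arbitrary small analytic perturbation. A correction from a fixed finite dimensional space then yields a global solution. Thus only finitely many modes can obstruct global existence, although the equations are ill-posed near the top of the bubble.
\end{remark}

\begin{remark}
Our solutions start in the developed stage of the instability. We do not prove that a small sinusoidal perturbation of the flat interface reaches this stage. Nor do we determine whether any mode needs adjustment other than the trivial ones, vertical translation and change of frame.
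\end{remark}

\subsection{The difficulty and the strategy}
There are two difficulties. The equations lose half a derivative near the bubble for all time. The geometry also degenerates: the spike has length $t^2$ and width $t^{-1}$, and its tip has radius $t^{-3}$.

\subsubsection{Stretching against the loss of derivatives}
In \cite{Su} the loss is paid for by a shrinking radius of regularity, which limits the lifespan. Here the flow stretches the whole interface, and stretching enlarges the radius of analyticity. We continue the solution to a complex domain of fixed width, which the complexified particle paths leave transversally. This outflow gains a full derivative, and it makes the linearized flow about the steady bubble compact.

\subsubsection{A rectangle instead of a half plane}
We map half a period of the fluid to a rectangle of height $1$ and length $L(t)$. The spike has unit width in this variable, and the nonlocal operators become difference equations with exponentially decaying kernels. One corner of the rectangle is sent to the focus of the nearly parabolic tip. The conformal map $Z$ and the complex velocity $V$ then remain holomorphic in a wide strip.

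\subsubsection{The spike}
Put $\sigma=V'/Z'$. The quantities $p=\sigma'/\sigma$ and $q=Z'''/Z'$ vanish for a uniformly stretched sheet, and also for the exact parabolic flow of John and Longuet-Higgins (see \cite{LP}). They obey damped transport equations whose error terms are small compared with the outflow. Hence one energy estimate controls the entire spike, tip included.

We use three ideas from elsewhere. These are Garabedian's treatment of holomorphic systems as symmetric hyperbolic ones \cite{GarPDE}, the Wiener-Hopf factorization of complete Bernstein functions \cite{Kw}, and the elimination of finitely many modes by Brouwer's theorem, as in \cite{MZ}.

\subsection{Outline of the paper}
In \S\ref{prelim} we derive the equations in the rectangle and give the local theory. \S\ref{statement} contains the quantitative theorem. In \S\ref{linear} we study the linearized system, and in \S\ref{estimates} we prove the nonlinear estimates. The global solutions are constructed in \S\ref{proof}, and Theorem \ref{main} is deduced in \S\ref{applications}. The appendix constructs the steady bubble with the analytic properties we need.

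\section{Preliminaries}\label{prelim}
We write $w=\alpha+i\eta$, $f'=\partial_wf$, $\langle\alpha\rangle=(1+\alpha^2)^{1/2}$, and
\[
f^\pm(w)=f(w\pm i),\qquad \Delta f=f^+-f^-,\qquad Tf(w)=f(w-2i),\qquad \Lambda=\langle\alpha\rangle^{1/3}.
\]
A holomorphic function is called \emph{real} if it is real on the real axis. We write $f\approx g$ if $|f/g|$ is bounded above and below, and $f\sim g$ if $f/g\to1$.

\subsection{Difference equations}
For a horizontal line $\Gamma$ and $\operatorname{dist}(w,\Gamma)<1$, set
\[
\K_0F(w)=\frac14\int_\Gamma\frac{F(\zeta)\,d\zeta}{\cosh\frac\pi2(\zeta-w)},\qquad
\K_1F(w)=\frac{\pi}{8i}\int_\Gamma\frac{F(\zeta)\,d\zeta}{\cosh^2\frac\pi2(\zeta-w)}.
\]

\begin{lemma}\label{diff}
If $f$ is holomorphic and polynomially bounded within distance $1$ of $\Gamma$, then
\[
f=\K_0(f^++f^-),\qquad f'=\K_1(\Delta f).
\]
Suppose instead that $f$ is holomorphic on the rectangle $w+[-\ell,\ell]+i[-1,1]$, $\ell\ge1$, and that $\Gamma$ is replaced by $w+[-\ell,\ell]$. Then the identities hold at $w$ up to $Ce^{-\pi\ell/2}$ times the integral of $|f|$ over the vertical sides.
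\end{lemma}
\begin{proof}
Apply Cauchy's formula with the kernel $\frac\pi2/\sinh\frac\pi2(\zeta-w)$ and with its square.
\end{proof}

Conversely, if $F$ is holomorphic near $\Gamma$, moving the contour shows that $f=\K_0F$ solves $f^++f^-=F$, and that a primitive of $\K_1F$ solves $\Delta f=F$.

\subsection{The steady bubble}
The next lemma is proved in the appendix.

\begin{lemma}\label{steady}
There are $U>0$ and an even real function $V_0$, holomorphic for $|\eta|<2$, with $V_0(0)=U$, whose only zeros are simple zeros at $\pm i$. Define $Z_0$ by $V_0Z_0'=\pi U\coth\frac{\pi w}2$ and $Z_0(i)=i\pi$. Then:
\begin{itemize}
\item[(a)] $V_0^+V_0^-=2\Re Z_0^+$ on $\R$.
\item[(b)] For each $k$, $V_0$ extends to $|\eta|<k$ for large $\alpha$. There $V_0\sim(3\pi Uw)^{1/3}$, $V_0'/V_0\sim1/(3w)$ and $(V_0'/V_0)'=O(\alpha^{-2})$ as $\alpha\to\infty$.
\item[(c)] The function $b_0=V_0^+V_0^-/(\pi U\tanh\frac{\pi w}2)$ satisfies $b_0'>0$ on $\R$.
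\item[(d)] On $\eta=1$ we have $\Im Z_0'<0$, and for $\alpha>0$ also $\Re Z_0'>0$ and $0<\Im Z_0<\pi$.
\end{itemize}
\end{lemma}

Here $Z_0$ maps $\{\alpha>0,\ 0<\eta<1\}$ onto half a period of a steady flow with an infinite jet along $y=0$. Its complex velocity is $V_0$, and (a) is Bernoulli's law. The point $w=i$ is the top of the bubble, and $w=0$ corresponds to $x=-\infty$. Put
\[
\Theta_0=\frac{V_0}{Z_0'},\qquad \Pi_0=Z_0'-V_0V_0',\qquad \sigma_0=\frac{V_0'}{Z_0'},\qquad
iA_0=\frac{\Delta V_0\,V_0'^--\Pi_0^-}{Z_0'^+Z_0'^-}.
\]
By (a), $\Pi_0^++\Pi_0^-=-\Delta V_0\,\Delta V_0'$, so Lemma \ref{diff} gives $\Pi_0=O(\alpha^{-7/3})$. Hence, in every fixed strip, as $\alpha\to\infty$,
\begin{gather}
\sigma_0\approx Z_0'\approx\Lambda^{-1},\qquad V_0'\approx\Lambda^{-2},\qquad \Theta_0\approx b_0\approx\Lambda^2,\qquad b_0'/b_0\sim2/(3\alpha),\label{sizes}\\
\frac{\sigma_0'}{\sigma_0},\quad \frac{Z_0'''}{Z_0'},\quad \frac{b_0'}{2\sigma_0}-1,\quad \frac{A_0}{2\sigma_0^2}-1\ =\ O(\alpha^{-1}).\label{flat0}
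\end{gather}
By Cauchy's estimates, \eqref{flat0} also holds for all derivatives of these quantities.

By (c) and \eqref{sizes} we can fix $\rho\in(0,10^{-3})$ such that
\begin{equation}\label{out0}
\Im b_0(\alpha+is)\ge cs\Lambda^{-1}\qquad(\alpha\in\R,\ 0<s\le100\rho).
\end{equation}
Let $K$ be a large constant, to be chosen later. Take a smooth nondecreasing function $H$ on $[0,\infty)$ that equals $1+100\rho$ on a long initial interval, satisfies $H'\le(H-1)/(2\alpha)$, and is eventually equal to $K$. If the initial interval is long enough, then $V_0$ is holomorphic near the closure of
\[
\D=\{|\eta|<H(|\alpha|)\},
\]
and \eqref{sizes}, \eqref{out0} give the \emph{outflow condition}
\begin{equation}\label{outflow}
\Im\beta-H'\Re\beta>0\quad\text{on }\eta=H(\alpha),\ \alpha\ge0,
\end{equation}
for $\beta=\beta_0:=b_0^-$. Let $a$ be a large number, depending on $K$, such that $H=K$ on $[a,\infty)$. For $L\ge8a$, let $\D_L$ be the $2L$-periodic domain that agrees with $\D$ for $|\alpha|\le L$.

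\subsection{Governing equations in the rectangle}

\begin{definition}
A \emph{state} is a triple $(L,Z,V)$ with the following properties. The functions $V$ and $Z-2\log\sin\frac{\pi w}{2L}$ are even, real, $2L$-periodic and holomorphic near $\overline{\D_L}$. The only zeros of $Z'$ are simple zeros at the odd multiples of $L$.
\end{definition}

Given a state, put
\[
G=\Delta V\Big(\frac1{Z'^+}+\frac1{Z'^-}\Big),\qquad E=-\Delta V\,\Delta V',\qquad \varrho=\frac{V(L)-V(L-2i)}{Z''(L)} .
\]
For $|\eta|\le1+2\rho$ define odd functions $\Theta$ and $\Pi$ by
\begin{equation}\label{ThetaPi}
\Theta'=\K_1G-\sum_{n\in\mathbb Z}\frac{\pi^2\varrho/4}{\sinh^2\frac\pi2(w-(2n+1)L)},\qquad
\Pi=\K_0E+\sum_{n\in\mathbb Z}\frac{\pi}{\sinh\frac\pi2(w-2nL)},
\end{equation}
where $\Gamma$ is a line within $3\rho$ of $\R$. They satisfy
\begin{equation}\label{rec}
\Delta\Theta=G,\qquad \Pi^++\Pi^-=E,
\end{equation}
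and \eqref{rec} continues them to $\D_L$ in finitely many steps. The choice of $\varrho$ cancels the poles of $\Theta$ at $L\pm2i$. So the only singularities are simple poles, those of $\Theta$ at the odd multiples of $L$ and those of $\Pi$ at the even multiples. Our system is
\begin{equation}\label{system}
Z_t+\Theta Z'=V,\qquad V_t+\Theta V'=1-\frac{\Pi}{Z'},\qquad 2\dot L=\Theta(w+2L)-\Theta(w).
\end{equation}
Since $Z'$, $V'$ and $\Pi$ are odd about $L$, the terms in \eqref{system} have no pole there. Evaluation at $w=0$ shows that $V(0,t)$ is constant. With $L=\infty$, the pair $(Z_0,V_0)$ is a stationary solution, and $\Theta=\Theta_0$, $\Pi=\Pi_0$.

To interpret \eqref{system}, define $b$ and $A$ by
\begin{equation}\label{bA}
b=\Theta^+-\frac{\Delta V}{Z'^+}=\Theta^-+\frac{\Delta V}{Z'^-},\qquad
iAZ'^+Z'^-=\Delta V\,V'^--\Pi^-=\Delta V\,V'^++\Pi^+ .
\end{equation}
In each case the two expressions agree by \eqref{rec}. The functions $b$ and $A$ are real, they have no poles at $L\pm i$, and $b(0)=0$, $b(L)=\dot L$. With $D_t=\partial_t+b\,\partial_w$, the system gives
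\begin{equation}\label{surface}
D_tZ^\pm=V^\mp,\qquad D_tV^\mp=1\pm iAZ'^\pm .
\end{equation}

Suppose that $Z=x+iy$ maps the rectangle $0<\alpha<L$, $0<\eta<1$ injectively into $\{0<y<\pi\}$. Extend its image by reflections to a periodic domain $\Omega(t)$, and let $\mathbf v_1-i\mathbf v_2=V\circ Z^{-1}$. This is holomorphic at $Z(L)$, because $Z$ and $V$ are both even about $L$. By \eqref{surface}, the curve $Z(\R+i,t)$ moves with the fluid, and its acceleration minus gravity is normal to it. The Bernoulli pressure is therefore constant along this curve. So we obtain a solution of \eqref{euler}, seen in a frame rising with speed $V(0)$, and
\[
-\frac{\partial P}{\partial\vec n}=A|Z'^+| .
\]
The top of the bubble is $Z(i)$, and the tip of the spike is $Z(L+i)$.

\subsection{The local theory}
Let $\beta=b^-$. By \eqref{bA} and \eqref{surface}, near the upper boundary of $\D_L$ we have
\begin{equation}\label{top}
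\beta=T\Theta+\frac{V-TV}{TZ'},\qquad Z_t+\beta Z'=TV,\qquad V_t+\beta V'=1+\frac{T\Pi-(V-TV)TV'}{Z'} .
\end{equation}
All shifted quantities here are evaluated well inside $\D_L$. Differentiating once, we find that $\bq=(Z',V,V')$ solves
\begin{equation}\label{quasi}
\bq_t+\bA\bq'=\mathbf f .
\end{equation}
The coefficients $\bA$ and $\mathbf f$ are holomorphic functions of $\bq$ and of the shifted quantities and their derivatives. The matrix $\bA-\beta I$ has only one nonzero entry, in the row of $V'$ and the column of $Z'$. Multiplying the component $Z'$ by a large constant makes this entry as small as we wish. Thus, if $\nu\in\mathbb C$ is the outer normal,
\begin{equation}\label{positive}
\text{\eqref{outflow} implies that the Hermitian part of }\bar\nu\bA\text{ is positive definite.}
\end{equation}

\begin{lemma}\label{local}
Every state is the initial value of a unique short time solution of \eqref{system}. A solution on $[0,T_*)$ continues beyond $T_*$ if the following hold uniformly in time: $L$ is bounded; $V$ and $Z-2\log\sin\frac{\pi w}{2L}$ are bounded in $C^4(\D_L)$; $|Z'\tan\frac{\pi w}{2L}|$ is bounded below; and \eqref{outflow} holds for $\alpha\le L$.
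\end{lemma}
\begin{proof}
Rescale $w$ so that the period is fixed. Let $X_s$ be the space of holomorphic functions bounded in $C^1$ on the domain whose boundary has been moved outward by $s$, for small $|s|$. In $|\eta|\le1+2\rho$, the formulas \eqref{ThetaPi} use $Z$ and $V$ only at interior points. Elsewhere, \eqref{rec} uses $Z',V,V'$ at $w$ and at interior points. So the right side of the rescaled system is a bounded holomorphic map from a ball of $X_s^2\times\mathbb C$ into bounded holomorphic functions. As a map into $X_{s'}$, $s'<s$, it has bound and Lipschitz constant $C/(s-s')$. The Nirenberg-Nishida theorem \cite{Nishida} says that such an equation has a unique solution in $X_{s'}$ for a time $c(s-s')$. This proves the first claim.

For the second, restart at a time $t_0$ close to $T_*$. The same theorem continues the solution past $T_*$ in a domain smaller than $\D_L$ by an arbitrarily thin layer. In particular the shifted quantities in \eqref{quasi} are known past $T_*$.

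Near a point of the upper boundary, extend $\bq(t_0)$ to a function in $H^3(\R^2)$, not necessarily holomorphic, and solve
\[
\bq_t+\bA\,\partial_w\bq+\bA^*\partial_{\bar w}\bq=\mathbf f .
\]
This system is symmetric hyperbolic, so it has an $H^3$ solution for a time depending only on the $H^3$ norm of the data \cite{Kato}. The function $\partial_{\bar w}\bq$ solves a linear homogeneous system with the same principal part, and it vanishes initially in $\D_L$. By \eqref{positive} and the local energy inequality, it vanishes for $t>t_0$ in a region that extends a distance $c(t-t_0)$ beyond the boundary. By local uniqueness, this holomorphic solution agrees with the previous one where both are defined. Hence the solution at time $T_*$ is a state.
\end{proof}

\section{The main result: quantitative statement}\label{statement}

\subsection{The initial data}
Let $\cX$ be the space of pairs $h=(z,v)$ of even real holomorphic functions on $|\eta|<K+2$, with norm $\sup e^{|\alpha|}|h|$. For small $h\in\cX$ and large $L_0$ we take the state
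\begin{equation}\label{data}
L=L_0,\qquad Z=(Z_0+z)\circ\omega,\qquad V=(V_0+v)\circ\omega,\qquad \omega(w)=\frac{2L_0}\pi\sin\frac{\pi w}{2L_0}.
\end{equation}
For $h=0$ this is the steady flow with its jet cut off by a rounded tip. For any state we put
\[
\sigma=\frac{V'}{Z'},\qquad p=\frac{\sigma'}\sigma,\qquad q=\frac{Z'''}{Z'},\qquad \partial=K\partial_w,\qquad \tau=\frac1{\sigma(\alpha)} .
\]
These functions are regular at $w=L$, by parity. Since $\omega'''/\omega'=-(\pi/2L_0)^2$, Lemma \ref{steady} shows that the data \eqref{data} satisfy
\begin{equation}\label{dataflat}
\sum_{j\le4}\big(|\partial^jp|+|\partial^jq|\big)\le \frac{C_K}\alpha,\qquad \tau\approx\alpha^{1/3},\qquad |Z'|\le C\alpha^{-1/3}\qquad(a\le\alpha\le L_0).
\end{equation}

\subsection{The main theorem}
Let $S=\{|\eta|<1+\rho\}$. For a pair $g=(z,v)$ on $S$ define
\[
\|g\|^2=\iint_S\big(\Lambda^2|z|^2+\Lambda^4|v|^2\big)e^{-2\langle\alpha\rangle}\,d\alpha\,d\eta .
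\]
Let $\cH$ be the real Hilbert space of even real holomorphic pairs of finite norm. The subspace $\cX$ is dense in $\cH$: multiply by $e^{-\epsilon w^2}$ and convolve in $\alpha$ with a Gaussian. For a solution of \eqref{system} we set
\[
f=(Z-Z_0,\ V-V_0)\quad\text{for }|\alpha|\le L/2,\qquad f=0\quad\text{otherwise}.
\]

\begin{theorem}\label{quant}
There are constants $K,a,\mu,C>0$ and a finite dimensional subspace $\cN\subset\cX$ with the following property. Let $\delta_0$ be small, and let $L_0$ be large depending on $\delta_0$. For every $h\in\cX$ with $\|h\|_\cX\le\delta_0$ there is $\tilde h\in\cN$, $\|\tilde h\|_\cX\le C\delta_0$, such that the solution of \eqref{system} with the data \eqref{data} built from $h+\tilde h$ is global. It satisfies $L(t)\to\infty$, the bounds (AS1), (AS2) of \S\ref{estimates}, and
\[
\|f(t)\|\le C\delta_0e^{-\mu t},\qquad |p|+|q|\le C\tau^{-1/4}\quad(a\le\alpha\le L,\ |\eta|\le K).
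\]
\end{theorem}

\section{The linearized system}\label{linear}
Let $R_0=1/Z_0'$. The linearization of \eqref{system} at $(Z_0,V_0)$ is $g_t=\cL g$, where for $g=(z,v)$
\begin{gather*}
\cL g=\big(v-\Theta_0z'-Z_0'\theta,\ \ -\Theta_0v'-V_0'\theta-R_0\psi+R_0^2\Pi_0z'\big),\\
\theta'=\K_1\Big[\Delta v\,(R_0^++R_0^-)-\Delta V_0\big((R_0^2z')^++(R_0^2z')^-\big)\Big],\quad\theta(0)=0,\qquad
\psi=-\K_0\big[(\Delta V_0\,\Delta v)'\big].
\end{gather*}
Define the stronger norm
\[
\|g\|_*^2=\|\Lambda g\|^2+\int_{\partial S}\Lambda^{-1}\big(\Lambda^2|z|^2+\Lambda^4|v|^2\big)e^{-2\langle\alpha\rangle}d\alpha .
\]
Sets that are bounded in this norm are precompact in $\cH$. Indeed, the first term controls the tails. The second bounds the $L^2$ norms on horizontal segments up to $\partial S$, by subharmonicity. Montel's theorem applies in the interior.

\begin{proposition}\label{lin}
Let $g(t)$, $0\le t\le1$, be a $C^1$ curve of even real pairs that are holomorphic and bounded in $|\eta|<1+\frac32\rho$. Then
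\[
\sup_t\|g\|^2+\int_0^1\|g\|_*^2\,dt\le C\Big(\|g(0)\|^2+\sup_t\|g_t-\cL g\|^2\Big).
\]
The same holds on any subinterval.
\end{proposition}
\begin{proof}
Call a term \emph{bounded} if its norm on the region considered is at most $C\|g\|$.

First let $|\eta|\le1+\frac23\rho$, and use the lines $\Gamma=\R\pm\frac34i\rho$. Then only interior values of $g$ enter, so its derivatives are controlled by Cauchy's estimates. The kernels decay like $e^{-\pi|\alpha|/2}$, and integration from $0$ is a bounded operator on $L^2$ with the weight $e^{-2|\alpha|}$. By \eqref{sizes}, the $L^2$ norms of $\Lambda\theta e^{-|\alpha|}$, $\Lambda\theta'e^{-|\alpha|}$ and $\Lambda^4\psi e^{-|\alpha|}$ are at most $C\|g\|$. Hence $\cL g+\Theta_0g'$ is bounded here.

For $\eta\ge1+\frac12\rho$ we linearize \eqref{top} instead. The shifted terms again involve only interior values, and we obtain
\[
\cL g=-\beta_0g'-(0,\mathfrak n z')+\text{bounded},\qquad
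\mathfrak n=R_0^2\big(T\Pi_0-(V_0-TV_0)TV_0'\big)=O(\Lambda^{-2}).
\]
The lower boundary is symmetric. Note that $\beta_0-\Theta_0=O(\Lambda^{-1})$. Patching with cutoffs in $\eta$ therefore gives, on all of $S$,
\[
\cL g=-Bg'-(0,\tilde{\mathfrak n}z')+\text{bounded}.
\]
Here $B$ and $\tilde{\mathfrak n}$ are smooth, $B=\Theta_0+O(\Lambda^{-1})$, $\nabla B$ is bounded, and $\tilde{\mathfrak n},\nabla\tilde{\mathfrak n}=O(\Lambda^{-2})$. By \eqref{out0}, the outward component of $B$ on $\partial S$ is at least $c\Lambda^{-1}$.

Use the weights $W_1=N^2\Lambda^2e^{-2\langle\alpha\rangle}$ for $z$ and $W_2=\Lambda^4e^{-2\langle\alpha\rangle}$ for $v$, where $N$ is a large constant. For holomorphic $u$, $2\Re(Bu'\bar u)=B\cdot\nabla|u|^2$. Also $\operatorname{div}(W_jB)\le(C-c\Lambda^2)W_j$. By Green's formula, the transport terms contribute at most
\[
\iint_S(C-c\Lambda^2)\big(W_1|z|^2+W_2|v|^2\big)-c\int_{\partial S}\Lambda^{-1}\big(W_1|z|^2+W_2|v|^2\big).
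\]
Since $z'\bar v=\partial_w(z\bar v)$, the term with $\tilde{\mathfrak n}$ contributes at most
\[
C\|g\|^2+\frac CN\int_{\partial S}\Lambda^{-1}\big(W_1|z|^2+W_2|v|^2\big).
\]
For large $N$ the last integral is absorbed. Gronwall's inequality finishes the proof.
\end{proof}

\section{Estimates}\label{estimates}

\subsection{A priori assumptions}
Consider a solution with data \eqref{data}. We assume that throughout its interval of existence:
\begin{itemize}
\item[(AS1)] $\|f\|_{H^{10}(\D\cap\{|\alpha|<4a\})}\le\epsilon_1$.
\item[(AS2)] $\sigma\ne0$ and $\sum_{j\le2}(|\partial^jp|+|\partial^jq|)\le K^{-3}$ for $a\le\alpha\le L$, $|\eta|\le K$.
\item[(AS3)] On each time interval $[k,k+1]$ there is a number $\delta\le\bar\delta$ such that $\|f\|\le\delta$ and $L\ge30\log(1/\delta)$.
\end{itemize}
We choose $K$ large, then $a$ large, then $\epsilon_1$ small, and finally $\bar\delta$ small. Until the end of \S\ref{spike}, the constants $C$ do not depend on these parameters, and $C_K$ depends only on $K$.

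Put $r=Z''/Z'$. For $\alpha\ge a$ we have $(Z')''=qZ'$ with $|q|\le K^{-3}$. So, within distance $2K$ of a real point $\alpha$, the function $Z'$ differs from its tangent line at $\alpha$ by $O(K^{-1})(|Z'(\alpha)|+K|Z''(\alpha)|)$. This line is real, and $Z'$ has no real zero between $0$ and $L$. Consequently
\begin{equation}\label{r}
\begin{gathered}
|r|\le C/K\quad\text{if }|\eta|\ge K/4\text{ or }a\le\alpha\le L-K/2,\\
Z'=Z''(L)(w-L)\big(1+O(K^{-1})\big)\quad\text{if }|w-L|\le2K .
\end{gathered}
\end{equation}
In particular $G,E=O(e^{C|\alpha|/K})$ on the lines $|\eta|\le3\rho$, and $\varrho=O(e^{CL/K})$. Thus the part of \eqref{ThetaPi} that comes from $|\alpha|>4a$ is exponentially small for $|\alpha|\le3a$. By (AS1) and \eqref{flat0}, on $a\le\alpha\le3a$,
\begin{equation}\label{inflow}
p,\quad q,\quad \frac{b'}{2\sigma}-1,\quad \frac{b''}{\sigma},\quad \frac A{2\sigma^2}-1,\quad \frac{A'}{\sigma^2}\ =\ O(C_K/a),
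\end{equation}
together with four derivatives.

\subsection{Estimates in the spike}\label{spike}
Let $I=[2a,2L-2a]$. Let $\varpi(\alpha)>0$ be a weight, symmetric about $L$, with $|\varpi'|+K|\varpi''|\le CK^{-3}\varpi$. Define
\[
[g]=\sup_\eta\sum_{j\le4}\|\varpi\,\partial^jg(\cdot+i\eta)\|_{L^2(I)},\qquad
[g]_\infty=\sup_\eta\sum_{j\le2}\|\varpi\,\partial^jg(\cdot+i\eta)\|_{L^\infty(I)} .
\]
The suprema run over the heights $|\eta|\ge K/2$ at which $g$ is defined. When an estimate below reaches outside $I$ by a distance $O(K)$, we use \eqref{inflow}, at the cost of
\[
\mathfrak s=C_K\varpi(2a)/a .
\]
We write $g=\cO$ if, for every such weight,
\[
[g]\le C([p]+[q])+\mathfrak s\qquad\text{and}\qquad [g]_\infty\le C([p]_\infty+[q]_\infty)+\mathfrak s .
\]
Taking $\varpi=1$ shows that then $|\partial^jg|\le CK^{-3}$ for $j\le2$. We write $\cO'$ for the $w$-derivative of such a term. We will use two facts.

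\smallskip
\noindent\emph{(F1) If $g$ is holomorphic between two horizontal lines, its weighted norms on the intermediate lines are at most $C$ times those on the two lines, plus $\mathfrak s$.}
For $L^\infty$, apply the maximum principle to $g(w)/\cosh\frac{w-w_0}{4K}$. For $L^2$, let $F(\eta)=\int\chi\varpi^2|g|^2d\alpha$, where $\chi$ is a cutoff equal to $1$ on $I$. Subharmonicity gives $F''\ge-CK^{-3}F-\mathfrak s^2$, and the interval has length at most $2K$. In particular, for a real holomorphic function the top line controls all the others.

\smallskip
\noindent\emph{(F2) Let $M$ be a product or an average in $s$, $|s|\le4$, of the functions}
\[
Kr(w+is),\qquad \sigma(w+is)/\sigma(w),\qquad Z'(w+is)/Z'(w).
\]
\emph{Then $M\cO=\cO$, $(\partial M)\cO=\cO$ and $\cO\cdot\cO=K^{-3}\cO$.}
Indeed $\partial(Kr)=K^2q-(Kr)^2$. So $\partial^jM$ is bounded for $j\le3$. For $j=4,5$ it is bounded by $C$ plus $CK^2$ times shifts and averages of derivatives of $p,q$ of order at most $4$. Now apply Leibniz's rule. In each product at most one factor carries more than two of the four derivatives.

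\begin{lemma}\label{coeff}
We have $b'=2\sigma(1+\cO)$, $b''=\sigma\cO$, $A=2\sigma^2(1+\cO)$ and $A'=\sigma^2\cO$.
\end{lemma}
\begin{proof}
Evaluate \eqref{bA} and the equations for $V$ in \eqref{surface} at $w+i$ and at $w-i$, and subtract. This gives
\begin{equation}\label{two}
\Delta b=\frac{V(w+2i)-V(w-2i)}{Z'(w)}=:J,\qquad m_+A^++m_-A^-=-i\sigma J,
\end{equation}
where $m_\pm=Z'(w\pm2i)/Z'(w)$. Taylor's formula with integral remainder gives, for $|s|\le4$,
\begin{equation}\label{taylor}
\sigma(w+is)=\sigma(1+\cO),\qquad \frac{Z'(w+is)}{Z'(w)}=1+isr+\cO,\qquad \frac{Z''(w+is)}{Z'(w)}=r+\cO .
\end{equation}

We have $JZ'=i\int_{-2}^2(\sigma Z')(w+is)\,ds$, and the term $isr$ integrates to zero. Hence $J=4i\sigma(1+\cO)$. Next we use $V''=\sigma(pZ'+Z'')$ and $(\sigma Z'')'=\sigma(pZ''+qZ')$. Differentiating $JZ'$ once and twice,
\begin{align*}
J'&=-rJ+\frac i{Z'}\int_{-2}^2V''(w+is)\,ds=\sigma\cO,\\
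J''&=-2rJ'-qJ+\frac1{Z'}\Big\{(\sigma pZ')\Big|_{w-2i}^{w+2i}+i\int_{-2}^2\big(\sigma pZ''+\sigma qZ'\big)(w+is)\,ds\Big\}=\sigma\cO .
\end{align*}

On the top line of the domain of $b$, write $b''=Tb''+J''^-$. Represent $Tb''$ by Lemma \ref{diff} with $\ell=K$, applied to $b'$ minus its value at the centre of the rectangle. Do the same for the derivatives. By (F1),
\[
[b''/\sigma]\le C([p]+[q])+\mathfrak s+CK^Ce^{-K}[b''/\sigma],
\]
and likewise for $[\,\cdot\,]_\infty$. The last term is absorbed, so $b''=\sigma\cO$. Since $J=i\int_{-1}^1b'(w+is)\,ds$, it follows that $b'=2\sigma(1+\cO)$.

Let $\tilde A=A-2\sigma^2$. Then $m_+\tilde A^++m_-\tilde A^-=F$, where
\[
F=\sigma(-iJ-4\sigma)-2\sigma^2(m_++m_--2)-2\sum_\pm m_\pm\big((\sigma^\pm)^2-\sigma^2\big).
\]
Each of the three terms is $\sigma^2\cO$, and so is its $w$-derivative. For the second term this uses
\[
(m_++m_-)'=\frac{Z''(w+2i)+Z''(w-2i)-2Z''(w)}{Z'(w)}-r(m_++m_--2)=\cO .
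\]
Therefore
\[
\tilde A^++\tilde A^-=F-\sum_\pm(m_\pm-1)\tilde A^\pm,
\]
where $K(m_\pm-1)$ and $Km_\pm'$ are linear combinations of factors of the type in (F2). Solve this equation on the top line as before, now using $\K_0$, first in $[\,\cdot\,]_\infty$ and then in $[\,\cdot\,]$. The terms containing $\tilde A$ carry a factor $K^{-1}$ or $K^Ce^{-K}$ and are absorbed. This gives $\tilde A=\sigma^2\cO$. The same argument for the differentiated equation gives $\tilde A'=\sigma^2\cO$.
\end{proof}

\begin{lemma}\label{transport}
With $D=\partial_t+\beta\partial_w$,
\[
D\sigma=-\sigma^2(1+\cO),\qquad Dp+3\sigma p=\sigma(\cO'+K^{-1}\cO),\qquad Dq+4\sigma q=\sigma(\cO'+K^{-1}\cO).
\]
\end{lemma}
\begin{proof}
By \eqref{surface}, $DZ=TV$ and $DV=1-iA^-TZ'$. Hence
\[
D\sigma=-iA'^-m_--iA^-\frac{TZ''}{Z'}-\sigma\,T\sigma\,m_- .
\]
By \eqref{taylor} and Lemma \ref{coeff}, this equals $-2i\sigma^2r-\sigma^2(1-2ir)+\sigma^2\cO$. The terms in $r$ cancel, which proves the first identity. The second follows from $Dp=(D\sigma/\sigma)'-\beta'p$.

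For the third, differentiate $DZ=TV$ three times and use $V'''=\sigma Z'(p'+p^2+2pr+q)$:
\[
Dq=-2\beta'q-3\beta''r-\beta'''+m_-T\sigma\,\big(Tp'+T(p^2+2pr)+Tq-q\big).
\]
Here $Tq-q=-i\int_0^2q'(w-is)\,ds=\cO'$. Lemma \ref{coeff} and (F2) give the claim.
\end{proof}

\begin{proposition}\label{far}
For $2a\le\alpha\le L$ and $|\eta|\le K$, we have $\tau\ge1$ and
\[
\sum_{j\le2}\big(|\partial^jp|+|\partial^jq|\big)\le C_Ka^{-5/12}\tau^{-1/4}.
\]
\end{proposition}
\begin{proof}
By (F1), the pointwise bounds in Lemma \ref{coeff}, and the one for $D\sigma$, hold at all heights. It follows that
\[
(\partial_t+b(\alpha)\partial_\alpha)\tau=1+O(K^{-1}),\qquad (\partial_t+\Re\beta\,\partial_\alpha)\tau=1+O(K^{-1}).
\]
So $\tau$ increases along surface particles. Since $\tau\ge1$ initially and at $\alpha=2a$, we get $\tau\ge1$.

Fix a time $t_1$. For $t\le t_1$ put
\[
\phi=\tau^2(\tau+t_1-t)^{-3/2},\qquad \varpi^2=\phi/\tau,\qquad
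\mathcal E=\sum_{j\le4}\int_I\int_0^K\phi\,\big(|\partial^jp|^2+|\partial^jq|^2\big)\,d\eta\,d\alpha .
\]
The weight $\varpi$ is admissible by (AS2), and $(\partial_t+\Re\beta\,\partial_\alpha)\phi\le(2+C/K)\varpi^2$.

Let $e$ denote $Dp+3\sigma p$ or $Dq+4\sigma q$, and let $u$ denote $\partial^jp$ or $\partial^jq$, respectively. Then
\[
Du=-(n+2j)\sigma u+\partial^je+O\Big(K^{-1}|\sigma|\sum_{i\le4}(|\partial^ip|+|\partial^iq|)\Big),
\]
with $n=3$ or $n=4$. The last term collects the commutators, by Lemma \ref{coeff} and (AS2). We differentiate $\mathcal E$ and apply Green's formula. Write $N=[p]+[q]$. There are four contributions.

\emph{The area terms.} As a planar vector field, $\beta$ has divergence $2\Re\beta'=(4+O(K^{-1}))/\tau$. The coefficient of $\varpi^2|u|^2$ is therefore at most $2+4-6+C/K$. The height is $K$, so by (F1) these terms and the commutators are at most $C(N+\mathfrak s)^2$.

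\emph{The horizontal sides.} On $\eta=0$ we have $\Im\beta<0$, which has the favourable sign. On $\eta=K$ we have $\Im\beta\ge K/\tau$. By (F1), the total contribution is at most $-cKN^2+K\mathfrak s^2$.

\emph{The errors.} On $K/2\le\eta\le K$ we use Lemma \ref{transport}. The part $K^{-1}\cO$ contributes at most $C(N+\mathfrak s)^2$. For the part $\cO'$ we use $g'\bar u=\partial_w(g\bar u)$ to reduce it to line integrals, with the same bound. On $0\le\eta\le K/2$ we use that $e$ is holomorphic. On the lines $\eta=\pm\frac34K$, the weighted $L^2$ norm of $e/\sigma$ is at most $CK^{-1}N+\mathfrak s$. By (F1) and Cauchy's estimates, the same is true of $(\partial^je)/\sigma$ on every line $0\le\eta\le K/2$. The contribution is again at most $C(N+\mathfrak s)^2$.

\emph{The vertical sides.} They are symmetric to each other, and $|\beta|\le Ca^{2/3}$ on $\alpha=2a$. By \eqref{inflow} they contribute at most $C_Ka^{-4/3}\phi(2a,t)$. This also dominates the terms in $\mathfrak s^2$.

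For large $K$ we conclude that $\dot{\mathcal E}\le C_Ka^{-4/3}\phi(2a,t)$. Since $\tau(2a,t)\approx a^{1/3}$, we have $\int_0^{t_1}\phi(2a,t)\,dt\le Ca^{1/2}$. By \eqref{dataflat} and $\phi\le\tau^{1/2}$, we also have $\mathcal E(0)\le C_Ka^{-5/6}$. Thus $\mathcal E(t_1)\le C_Ka^{-5/6}$. At $t=t_1$ the weight is $\phi=\tau^{1/2}$, and Sobolev's inequality finishes the proof.
\end{proof}

We now fix $K$, and then $a$ so large that Proposition \ref{far} and \eqref{inflow} give (AS2) with the bound $\frac12K^{-3}$. From here on, constants may depend on $K$ and $a$.

\subsection{Estimates in the bubble}

\begin{lemma}\label{near}
Let $\bar\delta$ and the initial value of the norm in (AS1) tend to zero. Then this norm tends to zero uniformly in time.
\end{lemma}
\begin{proof}
By (AS1), (AS2) and \eqref{r}, $f$ is locally bounded in $\D$. By (AS3) and Vitali's theorem, $f\to0$ locally uniformly in $\D$, uniformly in time. By \eqref{ThetaPi} and \eqref{rec}, the same holds for $\Theta-\Theta_0$ and $\Pi-\Pi_0$. It remains to treat a thin layer
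\[
\{-d<\xi<0,\ |\alpha|<4a\},\qquad \xi=\eta-H(|\alpha|).
\]

In this layer the shifted quantities in \eqref{quasi} converge, with all derivatives, to their steady values. By (AS1), $\bq$ is bounded in $C^7$. Let $\mathbf d$ be the difference between $\bq$ and its steady value. For $j\le9$ we then have, pointwise,
\[
\big|\partial_t\mathbf d^{(j)}+\bA\mathbf d^{(j+1)}\big|\le C\sum_{i\le9}|\mathbf d^{(i)}|+o(1).
\]
For small $d$ and $\epsilon_1$, \eqref{positive} shows that the Hermitian part of $(\partial_w\xi)\bA$ is uniformly positive in the layer. At the ends $\alpha=\pm4a$, the Hermitian part of $\pm\bA$ is positive, because $\pm\Re\beta_0>0$ there.

Let $\chi(\xi)$ be a cutoff that equals $1$ near $0$ and vanishes near $-d$. Put
\[
\mathcal F=\sum_{j\le9}\iint\chi(\xi)e^{-N\xi}|\mathbf d^{(j)}|^2 .
\]
For a holomorphic vector $u$ and a weight $W$, $W\langle\bA u',u\rangle=\partial_w\langle W\bA u,u\rangle-\langle\partial_w(W\bA)u,u\rangle$. All boundary terms therefore have the favourable sign. The terms containing $\chi'$ are supported in the interior of $\D$, so they are $o(1)$. Hence $\dot{\mathcal F}\le(C-cN)\mathcal F+o(1)$, and we take $N$ large.
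\end{proof}

\subsection{Comparison with the linearized system}
Consider a time interval $[k,k+1]$, with $\delta$ as in (AS3). Let $X=12\log(1/\delta)$. We replace $f$ by the element of $\cH$ given by
\[
f^\flat(w)=\frac1{2\pi i}\int_\gamma\frac{e^{-(\zeta-w)^2}}{\zeta-w}f(\zeta)\,d\zeta ,
\]
where $\gamma$ consists of the two horizontal sides of the positively oriented rectangle $|\Re\zeta|\le X$, $|\Im\zeta|\le1+2\rho$.

\begin{lemma}\label{remainder}
As $\delta\to0$, we have $\|f^\flat-f\|+\|f^\flat_t-\cL f^\flat\|=o(\delta)$, uniformly in time.
\end{lemma}
\begin{proof}
Write $f=(z,v)$, $Y=\delta e^{|\alpha|}$ and $e=\Lambda|z'|+\Lambda^2|v'|$. Cauchy's estimates give $e\le CY$ for $|\eta|\le1+\rho/2$.

For $|\alpha|\ge a$, the logarithmic derivatives of $Z'/Z_0'$ and $V'/V_0'$ are $O(1/K)$, and these ratios are close to $1$ on the real axis as long as $Y$ is small. Together with (AS1), this gives
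\[
e+|Z_0'/Z'|\le C\max(1,Y^{1/8})\qquad(|\eta|\le1+100\rho,\ |\alpha|\le L/2).
\]
Apply the three circles theorem to the discs centred at height $\pm(1-24\rho)$ with radii $24.5\rho$, $26\rho$ and $100\rho$. We obtain
\begin{equation}\label{e}
e\le C\min(Y^{3/4},Y^{1/8})\qquad(|\eta|\le1+2\rho).
\end{equation}

We first discard the tails. On $|\alpha|\ge X/2$, the functions $f$, $f^\flat$, $f^\flat_t$, $\cL f^\flat$, and all the integrands in \eqref{ThetaPi} and in $\cL$, are $O(e^{2|\alpha|/3})$. The operators $\K_0$, $\K_1$ and integration from $0$ are bounded in the weighted norm. So this region contributes $O(e^{-X/6})=O(\delta^2)$. Since $L\ge30\log(1/\delta)$, the poles in \eqref{ThetaPi} other than $w=0$ also contribute $O(\delta^2)$. On $|\alpha|\le\frac34X$, Cauchy's formula shows that $f^\flat-f$ and its derivatives, including the one in $t$, are $O(e^{-cX^2})$.

It remains to bound the terms of \eqref{system} that are at least quadratic in $f$, for $|\alpha|\le X/2$. Let $\theta,\psi$ be the linear expressions of \S\ref{linear}, and let $R=1/Z'$. We have $R-R_0=-RR_0z'$ and $R-R_0+R_0^2z'=RR_0^2z'^2$, while $\Delta v$ is an integral of $v'$. Thus \eqref{sizes}, \eqref{ThetaPi} and \eqref{e} give, up to the tails,
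\begin{align*}
\Lambda|\Theta-\Theta_0|+\Lambda^4|\Pi-\Pi_0|&\le C\min(Y^{3/4},Y^{1/4}),\\
\Lambda|\Theta-\Theta_0-\theta|+\Lambda^4|\Pi-\Pi_0-\psi|&\le C\min(Y^{3/2},Y^{3/8}).
\end{align*}
We used here that these majorants grow no faster than $e^{3|\alpha|/2}$, and that $3/2<\pi/2$. Up to sign, the two components of the remainder are
\begin{align*}
N_1&=(\Theta-\Theta_0)z'+Z_0'(\Theta-\Theta_0-\theta),\\
N_2&=(\Theta-\Theta_0)v'+V_0'(\Theta-\Theta_0-\theta)+R_0(\Pi-\Pi_0-\psi)+(R-R_0)(\Pi-\Pi_0)+\Pi_0RR_0^2z'^2 .
\end{align*}
They are regular at $w=0$, and
\[
\Lambda|N_1|+\Lambda^2|N_2|\le C\Lambda^{-1}\min(Y^{3/2},Y^{1/2}).
\]
Therefore
\[
\|(N_1,N_2)\|^2\le C\delta^2\int\Lambda^{-2}\min(Y,Y^{-1})\,d\alpha\le C\delta^2\big(\log(1/\delta)\big)^{-2/3}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{quant}}\label{proof}
Let $\delta_k=\delta_0e^{-\mu k}$, where $0<\mu\le1$ will be chosen in Step 3.

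\medskip
\noindent\textbf{Step 1. Continuation by one unit of time.}
Let $C_*\ge1$ be given, let $\delta_0$ be small depending on $C_*$, and let $L_0$ be large. Take data with $\|h\|_\cX\le C_*\delta_0$. Suppose that the solution exists on $[0,k]$ and that
\begin{equation}\label{survive}
\|f(j)\|\le C_*\delta_j\qquad(j=0,\dots,k).
\end{equation}
We claim that it exists on $[0,k+1]$ and satisfies (AS1)-(AS3) there, with $\delta=C_1C_*\delta_j$ on $[j,j+1]$. Here $C_1\ge2$ depends only on the constant in Proposition \ref{lin}.

As $L_0\to\infty$, $f(0)\to h$ in the norm $\|\cdot\|$ and in the norm of (AS1), uniformly in $h$. Together with \eqref{dataflat}, this shows that the assumptions hold strictly at $t=0$. As long as they hold, each of them improves:
\begin{itemize}
\item (AS1) improves by Lemma \ref{near}, and (AS2) by Proposition \ref{far}.
\item The bound for $\|f\|$ improves by \eqref{survive}, Lemma \ref{remainder} and Proposition \ref{lin}.
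\item Since $b'=2\sigma(1+\cO)>0$ on $[2a,L]$, we have $\dot L=b(L)\ge b(2a)\ge30$. This maintains the lower bound for $L$.
\end{itemize}
Since $\sigma\le1$ on $[2a,L]$, we also have $\dot L\le C+3L$. So $L$ is bounded on bounded time intervals. The bounds on $Z$ and $V$ required in Lemma \ref{local} now follow from (AS1), (AS2) and \eqref{r}. The outflow condition holds for $\alpha\le2a$ by closeness to the steady state, and for $\alpha\ge2a$ by Lemma \ref{coeff}. The claim follows by continuity.

\medskip
\noindent\textbf{Step 2. The linearized time-one map.}
Given $h\in\cX$, apply Step 1 with $k=0$ to the data $\delta_0h$. Let $\delta_0\to0$ and $L_0\to\infty$. By Lemma \ref{remainder}, the curves $g=f^\flat/\delta_0$ satisfy
\[
\|g(0)-h\|+\sup_{0\le t\le1}\|g_t-\cL g\|\to0 .
\]
By Proposition \ref{lin}, $g(1)$ has a limit $Mh$, which is the same for every family of curves with this property. So $M$ is linear and extends to a bounded operator on $\cH$. Every curve $g$ as in Proposition \ref{lin} satisfies
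\begin{equation}\label{duhamel}
\|g(1)-Mg(0)\|\le C\sup_t\|g_t-\cL g\| .
\end{equation}

The operator $M$ is compact. Indeed, let $h_n\in\cX$ be bounded in $\cH$, and choose curves $g_n$ as above with errors at most $1/n$. Then $\int_0^1\|g_n\|_*^2dt$ is bounded. By Fatou's lemma there is a time $t$ at which $\|g_n(t)\|_*$ is bounded along a subsequence. A further subsequence of $g_n(t)$ converges in $\cH$. By Proposition \ref{lin} on $[t,1]$, so does the corresponding subsequence of $Mh_n$.

\medskip
\noindent\textbf{Step 3. The choice of $\tilde h$.}
Choose $\mu\in(0,1)$ such that $M$ has no spectrum of modulus $e^{-\mu}$. Let $\cH=\cH_u\oplus\cH_s$ be the splitting into the spectral parts outside and inside this circle, with projections $\pi_u,\pi_s$. The space $\cH_u$ is finite dimensional. For some $\lambda<1$,
\[
\|M^k\pi_s\|\le C(\lambda e^{-\mu})^k,\qquad \|(M|_{\cH_u})^{-k}\|\le C(\lambda e^{\mu})^k .
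\]
Since $\cX$ is dense, there is a subspace $\cN\subset\cX$ that $\pi_u$ maps isomorphically onto $\cH_u$. Fix $h$ with $\|h\|_\cX\le\delta_0$. We parametrize $\tilde h\in\cN$ by $\xi=\pi_u(h+\tilde h)$, where $\xi$ lies in the ball $B=\{\xi\in\cH_u:\|\xi\|\le\delta_0\}$. Then $\|h+\tilde h\|_\cX\le C\delta_0$.

Let $B_k\subset B$ be the set of $\xi$ for which the solution exists on $[0,k]$ and satisfies \eqref{survive}. For $\xi\in B_k$, Step 1 gives uniform bounds on $[0,k+1]$. By Montel's theorem and uniqueness, the solution on that interval depends continuously on $\xi\in B_k$. By induction, each $B_k$ is closed.

Let $g_k$ be the orthogonal projection of $f(k)$ onto $\cH$. Let $\varepsilon>0$ be given. If $\delta_0$ is small and $L_0$ is large, Lemma \ref{remainder} and \eqref{duhamel} give
\begin{equation}\label{recursion}
g_0=h+\tilde h+e_{-1},\qquad g_{k+1}=Mg_k+e_k\quad\text{on }B_k .
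\end{equation}
The errors are continuous in $\xi$, with $\|e_{-1}\|\le\varepsilon\delta_0$ and $\|e_k\|\le\varepsilon\delta_k$. Moreover $\|f(k+1)-g_{k+1}\|\le\varepsilon\delta_k$.

For $\varepsilon\le1$, \eqref{recursion} implies $\|\pi_sg_{k+1}\|\le C\delta_{k+1}$, with $C$ independent of $C_*$. So we can fix $C_*$, before $\varepsilon$ and $\delta_0$, such that $B_0=B$ and
\begin{equation}\label{criterion}
\xi\in B_k\ \text{ and }\ \|\pi_ug_{k+1}\|\le\delta_{k+1}\quad\Longrightarrow\quad\xi\in B_{k+1}.
\end{equation}

By Tietze's theorem, extend each $\pi_ue_k$ continuously from $B_k$ to $B$, with the bound $C\varepsilon\delta_k$. For small $\varepsilon$, the map
\[
\xi\mapsto-\pi_ue_{-1}(\xi)-\sum_{k\ge0}M^{-k-1}\pi_ue_k(\xi)
\]
is continuous and sends $B$ into itself. By Brouwer's theorem it has a fixed point $\xi$. If this $\xi$ lies in $B_k$, then \eqref{recursion} gives
\[
\pi_ug_{k+1}=-\sum_{j>k}M^{k-j}\pi_ue_j(\xi),\qquad \|\pi_ug_{k+1}\|\le C\varepsilon\delta_{k+1}\le\delta_{k+1}.
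\]
By \eqref{criterion} and induction, $\xi\in B_k$ for all $k$. So the solution is global. The estimates follow from Step 1, Proposition \ref{far} and \eqref{inflow}. \qed

\section{Applications: the bubble, the spike and the Taylor sign}\label{applications}
We prove Theorem \ref{main} for the solutions of Theorem \ref{quant}. They form an infinite dimensional family, since $h$ may range over a ball in a complement of $\cN$.

\subsection{The interface is embedded}
We claim that $\Re Z'>0$ and $\Re V'>0$ for $a\le\alpha<L$, $0\le\eta\le1$. For $\alpha\le L-K/2$, both functions have argument $O(1/K)$, by \eqref{r} and (AS2). Near $L$, the functions $Z'/(L-w)$ and $\sigma$ have logarithmic derivative $O(1/K)$. They are positive on the real axis and, by parity, on the line $\alpha=L$. So their arguments are $O(K^{-1}\min(1,L-\alpha))$. On the other hand $|\arg(L-w)|\le\frac\pi2-c\min(1,L-\alpha)$. This proves the claim.

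Integrating in $\eta$ gives $\Im Z^+>0$ and $\Im V^+>0$ on $[a,L)$. By \eqref{surface}, $\Im Z^+$ decreases along particles there. It is less than $\pi$ initially, by \eqref{dataflat}. On $[0,3a]$ it decreases in $\alpha$ from the value $\pi$, by (AS1) and Lemma \ref{steady}(d). Hence $0<\Im Z^+<\pi$ on $(0,L)$.

The arc $Z^+([0,L])$ is simple. Indeed, $\Im Z^+$ is strictly monotone on $[0,3a]$, $\Re Z^+$ is strictly increasing on $[a,L]$, and $\Re Z^+<\Re Z^+(3a)$ on $[0,a]$ by (AS1). The other three sides of the rectangle are mapped monotonically into the lines $y=0$ and $y=\pi$. By the argument principle, $Z$ is injective on the rectangle. So we have a solution of \eqref{euler} with an embedded analytic interface.

\subsection{The bubble}
The line $\eta=1$ is interior to $S$. So $f$ and all its derivatives are $O(e^{-\mu t})$ on bounded parts of this line. Beyond $\alpha=a$, $\Re Z^+$ is increasing, and $\Re Z_0^+\to\infty$. So the rest of the interface stays outside any given bounded set. The constant $V(0,t)$ converges to $U$, and therefore equals $U$. This proves (1).

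\subsection{The spike}
The tip is a fluid particle, because $b(L)=\dot L$. With the weight $\varpi=\tau^{1/4}$, Theorem \ref{quant} and (F1) show that the error terms in Lemma \ref{coeff}, and the one in the equation for $\sigma$, are $O(\tau^{-1/4})$ at every height.

Let $\sigma_s=\sigma(L,t)$ and $k_s=-Z''(L,t)>0$. By parity, $\sigma'$, $Z'$ and $Z'''$ vanish at $L$. Lemma \ref{transport} gives $\dot\sigma_s=-\sigma_s^2(1+O(\sigma_s^{1/4}))$, so that
\[
\sigma_s=t^{-1}\big(1+O(t^{-1/4})\big).
\]
Differentiating $DZ=TV$ twice and evaluating at $L$, we get
\[
\dot k_s=-V''(L-2i)-2\beta'(L)k_s=-3\sigma_sk_s\big(1+O(t^{-1/4})\big).
\]
The error is integrable against $dt/t$. Hence $k_s=c^{-1}t^{-3}(1+O(t^{-1/4}))$ for some $c>0$.

Up to relative errors $O(t^{-1/4})$, we have $Z'(L+i)=-ik_s$, $Z''(L+i)=-k_s$ and $A(L)=2\sigma_s^2$. With the same accuracy, by \eqref{surface},
\[
\kappa_s=\frac{|\Im(Z''/Z')|}{|Z'|}(L+i)=\frac1{k_s},\qquad
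\ddot x_s-1=iA(L)Z'(L+i)=2\sigma_s^2k_s .
\]
These are the two laws in (2). Integrating the second one twice gives the formula for $x_s$.

\subsection{The Taylor sign}
For the steady bubble, \eqref{surface} at $\alpha=0$ gives $A_0(0)=i/Z_0'(i)$. This is negative, by Lemma \ref{steady}(d). By closeness to the steady state, $A<0$ on a fixed neighbourhood of $\alpha=0$ for all $t\ge0$. On $[a,L]$ we have $A>0$, by \eqref{inflow} and Lemma \ref{coeff}. Finally, $b(0)=0$ and $b'\ge c>0$ on $[0,2a]$. So every particle with $\alpha>0$ reaches $[a,L]$ in finite time. This proves (3) and completes the proof of Theorem \ref{main}. \qed

\appendix
\section{The steady bubble}
We prove Lemma \ref{steady}. We use two classical consequences of the Herglotz representation \cite[Chapters 6 and 7]{SSV}. Let $F$ be holomorphic and nonzero off $(-\infty,0]$, positive on $(0,\infty)$, and such that $-\pi\le\arg F\le0$ in the upper half plane. Then
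\[
F(\zeta)=c+\int_{[0,\infty)}\frac{d\nu(s)}{s+\zeta},\qquad c\ge0,\quad\nu\ge0 .
\]
Moreover, $\log F$ has a representation of the same kind, after a subtraction, with a unique density taking values in $[0,1]$. In both cases the measure vanishes on any interval across which $F$ is holomorphic and positive, and the first one also vanishes where $F$ is holomorphic and negative.

\subsection{A fixed point}
For a probability measure $m$ on $[0,1]$ put
\[
Q(\lambda)=\int_{[0,1]}\int_0^\lambda\frac{ds}{(1+s)(1+rs)}\,dm(r).
\]
The inner integral is the mean of $\lambda/(1+s\lambda)$ over $r\le s\le1$. So $Q/\lambda$ is a nonconstant average of the functions $1/(1+s\lambda)$, $0<s\le1$. Hence
\[
Q(\lambda)=\lambda\exp\Big(-\int_1^\infty\vartheta(s)\Big(\frac1{s^2}-\frac1{s^2+\lambda}\Big)2s\,ds\Big),\qquad 0\le\vartheta\le1,\quad\vartheta\not\equiv0 .
\]
Define, for $\zeta\notin(-\infty,-1]$,
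\[
v(\zeta)=\zeta\exp\Big(-\int_1^\infty\vartheta(s)\Big(\frac1s-\frac1{s+\zeta}\Big)ds\Big).
\]
Then $v(\zeta)v(-\zeta)=Q(-\zeta^2)$, and
\begin{equation}\label{arg}
0<\arg\zeta-\arg(1+\zeta)\le\arg v(\zeta)<\arg\zeta\qquad(\Im\zeta>0).
\end{equation}
So $1/v=1/\zeta+c+\int_{[1,\infty)}d\nu(s)/(s+\zeta)$. With $\lambda=-\zeta^2$ and $r=s^{-2}$, this gives
\[
\frac1{v(\zeta)}+\frac1{v(-\zeta)}=\int_{[0,1]}\frac{dn(r)}{1+r\lambda}
\]
for a positive measure $n$. Letting $\zeta\to0$ shows that its mass is $\kappa=2\int_1^\infty\vartheta s^{-2}ds>0$.

The map $m\mapsto n/\kappa$ is weakly continuous. Indeed, weak convergence of $m$ implies locally uniform convergence of $Q$, hence weak-$*$ convergence of $\vartheta$, hence convergence of $v$ and of the moments of $n$. By the Schauder-Tychonoff theorem the map has a fixed point. For this $m$,
\begin{equation}\label{fixed}
\kappa(1+\lambda)\frac{dQ}{d\lambda}=\frac1{v(\zeta)}+\frac1{v(-\zeta)} .
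\end{equation}

Put $V_0(w)=\gamma\,v(\cosh\frac{\pi w}2)$ with $\gamma^2=\kappa v(1)$, and let $U=\gamma v(1)=\gamma^3/\kappa$. The map $w\mapsto\cosh\frac{\pi w}2$ sends the strip $|\eta|<2$ into $\mathbb C\setminus(-\infty,-1]$. So $V_0$ has the stated analyticity and zeros. For real $\alpha$,
\[
Q_0:=V_0^+V_0^-=\gamma^2Q\big(\sinh^2\tfrac{\pi\alpha}2\big),
\]
and \eqref{fixed} becomes
\begin{equation}\label{bernoulli}
Q_0'=\pi U\tanh\frac{\pi\alpha}2\Big(\frac1{V_0^+}+\frac1{V_0^-}\Big)=Z_0'^++Z_0'^- .
\end{equation}
Since $Q_0(0)=0=\Re Z_0(i)$, this proves (a).

The function $(1+\lambda)Q/\lambda$ is positive and nondecreasing on $[0,\infty)$. So $b_0$ is the product of $\tanh\frac{\pi\alpha}2$ and a positive even function that is nondecreasing for $\alpha\ge0$. This proves (c).

On $\eta=1$ we have $Z_0'=\pi U\tanh\frac{\pi\alpha}2/V_0$, and \eqref{arg} gives $0<\arg V_0<\pi/2$ for $\alpha>0$. Also $Z_0'(i)=-i\pi U/\gamma$. This gives the signs of $Z_0'$ in (d). The bound $\Im Z_0^+>0$ follows from monotonicity and from (b), since $\Im Z_0^+=\int_0^1\Re Z_0'\,d\eta>0$ for large $\alpha$.

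\subsection{The asymptotics of the jet}
The function $Q$ is concave and increasing as a function of $\log(1+\lambda)$, and $Q(0)=0$. Therefore $Q(s\lambda)/Q(\lambda)\to1$ as $\lambda\to\infty$, for each $s>0$.

By \eqref{arg}, the functions $\log(v(R\zeta)/v(R))$ form a normal family on $\mathbb C\setminus(-\infty,0]$. Any limit as $R\to\infty$ has bounded imaginary part, and its real part is constant on the imaginary axis. By reflection and Liouville's theorem it vanishes. Hence $V_0(\alpha+\zeta)/V_0(\alpha)\to1$, locally uniformly for $|\Im\zeta|<2$. Now \eqref{bernoulli} gives $Q_0'\sim2\pi UQ_0^{-1/2}$. So $V_0\sim(3\pi Uw)^{1/3}$ on closed substrips of $|\eta|<2$.

Suppose that this extension and asymptotic formula are known for $|\eta|<k$ and large $\alpha$. Write \eqref{bernoulli} as
\[
Q_0'=\pi U\tanh\frac{\pi w}2\Big(\frac1{V_0^-}+\frac{V_0^-}{Q_0}\Big).
\]
The right side is $O(\alpha^{-1/3})$, while $Q_0\approx\alpha^{2/3}$. So for large $\alpha$ we can integrate this equation vertically up to height $k+1$. Then $V_0^+=Q_0/V_0^-$ extends $V_0$ to $|\eta|<k+2$, with the same asymptotics. By induction we reach every strip.

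Finally, $\ell=V_0'/V_0$ is bounded and satisfies $\ell^++\ell^-=Q_0'/Q_0\sim2/(3w)$. Lemma \ref{diff}, with a rectangle of half-length $\sqrt\alpha$, gives $\ell\sim1/(3w)$. Differentiating $Q_0'/Q_0$ with the help of \eqref{bernoulli}, we get $\ell'^++\ell'^-=O(\alpha^{-2})$. The same lemma then gives $\ell'=O(\alpha^{-2})$. This proves (b). \qed

\begin{thebibliography}{99}
\bibitem{ABZ} T. Alazard, N. Burq, C. Zuily, \emph{Cauchy theory for the water waves system in an analytic framework}, arXiv:2007.08329.
\bibitem{AD} T. Alazard, J.-M. Delort, \emph{Global solutions and asymptotic behavior for two dimensional gravity water waves}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem{BMO} G. Baker, D. Meiron, S. Orszag, \emph{Vortex simulations of the Rayleigh-Taylor instability}, Phys. Fluids 23 (1980).
\bibitem{BSW} T. Beck, P. Sosoe, P. Wong, \emph{Duchon-Robert solutions for the Rayleigh-Taylor and Muskat problems}, arXiv:1209.1113.
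\bibitem{BC} G. Birkhoff, D. Carter, \emph{Rising plane bubbles}, J. Math. Mech. 6 (1957).
\bibitem{CS} V. Cherniavski, Yu. Shtemler, \emph{The nonlinear asymptotic stage of the Rayleigh-Taylor instability with wide bubbles and narrowing spikes}, arXiv:1308.6649.
\bibitem{CW} P. Clavin, F. Williams, \emph{Asymptotic spike evolution in Rayleigh-Taylor instability}, J. Fluid Mech. 525 (2005).
\bibitem{DT} R. Davies, G. I. Taylor, \emph{The mechanics of large bubbles rising through extended liquids and through liquids in tubes}, Proc. R. Soc. A 200 (1950).
\bibitem{DJC} L. Duchemin, C. Josserand, P. Clavin, \emph{Asymptotic behavior of the Rayleigh-Taylor instability}, Phys. Rev. Lett. 94 (2005), 224501.
\bibitem{DR} J. Duchon, R. Robert, \emph{Global vortex sheet solutions of Euler equations in the plane}, J. Differential Equations 73 (1988).
\bibitem{Ebin} D. Ebin, \emph{The equations of motion of a perfect fluid with free boundary are not well posed}, Comm. PDE 12 (1987).
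\bibitem{Gar} P. Garabedian, \emph{On steady-state bubbles generated by Taylor instability}, Proc. R. Soc. A 241 (1957).
\bibitem{GarPDE} P. Garabedian, \emph{Partial Differential Equations}, Wiley, 1964.
\bibitem{IP} A. Ionescu, F. Pusateri, \emph{Global solutions for the gravity water waves system in 2d}, Invent. Math. 199 (2015).
\bibitem{Kato} T. Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Rational Mech. Anal. 58 (1975).
\bibitem{Kw} M. Kwa\'snicki, \emph{Spectral analysis of subordinate Brownian motions on the half-line}, Studia Math. 206 (2011).
\bibitem{Layzer} D. Layzer, \emph{On the instability of superposed fluids in a gravitational field}, Astrophys. J. 122 (1955).
\bibitem{LP} J.-G. Liu, R. Pego, \emph{In search of local singularities in ideal potential flows with free surface}, arXiv:2108.00445.
\bibitem{MZ} F. Merle, H. Zaag, \emph{Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$}, Duke Math. J. 86 (1997).
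\bibitem{Nishida} T. Nishida, \emph{A note on a theorem of Nirenberg}, J. Differential Geom. 12 (1977).
\bibitem{SSV} R. Schilling, R. Song, Z. Vondra\v cek, \emph{Bernstein Functions}, 2nd ed., De Gruyter, 2012.
\bibitem{SSW} L. Su, Q. Su, S. Wang, \emph{Global regularity for 2D gravity water waves with two retreating point vortices}, arXiv:2609.01250.
\bibitem{Su} Q. Su, \emph{On the transition of the Rayleigh-Taylor instability in 2d water waves}, arXiv preprint, July 2020.
\bibitem{SS} C. Sulem, P.-L. Sulem, \emph{Finite time analyticity for the two- and three-dimensional Rayleigh-Taylor instability}, Trans. Amer. Math. Soc. 287 (1985).
\bibitem{Tanveer} S. Tanveer, \emph{Singularities in the classical Rayleigh-Taylor flow: formation and subsequent motion}, Proc. R. Soc. A 441 (1993).
\bibitem{Taylor} G. I. Taylor, \emph{The instability of liquid surfaces when accelerated in a direction perpendicular to their planes. I}, Proc. R. Soc. A 201 (1950).
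\bibitem{VB} J.-M. Vanden-Broeck, \emph{Bubbles rising in a tube and jets falling from a nozzle}, Phys. Fluids 27 (1984).
\bibitem{Wu} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 2-D}, Invent. Math. 130 (1997).
\end{thebibliography}

\end{document}
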